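\documentclass[10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\p}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dd}{\,\mathrm{d}}
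\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}
\title{\bf Global Stability of Alfv\'en Waves in Inhomogeneous Ideal MHD with Large Density Variations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global existence and scattering for the density-dependent incompressible ideal MHD equations in $\R^2$ and $\R^3$, near a plasma at rest in a uniform magnetic field. The density may have localized variations of {\it arbitrary size}. The equilibrium is stable in weighted norms adapted to outgoing Alfv\'en waves if and only if the linearized equations have no trapped mode. This condition holds for an open dense set of densities, which contains explicit profiles of any contrast. For these densities a strong field gives global solutions for data of any size, as in the theorem of Bardos, Sulem and Sulem for constant density. The proof uses two observations. First, the derivative of the density along the field, which is the reflection coefficient of the waves, is frozen into the fluid, so that one multiplier stays coercive for all time. Second, the differentiated equations are triangular and the pressure is of lower order. The remaining local term is controlled by a limiting absorption principle.
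\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the ideal incompressible magnetohydrodynamic (MHD) system with variable density,
\begin{equation}\label{MHD}
\begin{cases}
D_t\rho=0,\\
\rho D_tu-B\cdot\nab B+\nab p=0,\\
D_tB-B\cdot\nab u=0,\\
\nab\cdot u=\nab\cdot B=0
\end{cases}
\qquad\text{in }[0,\infty)\times\R^d,\quad d\in\{2,3\}.
\end{equation}
The unknowns are the density $\rho>0$, the velocity $u$, the magnetic field $B$ and the total pressure $p$, and $D_t:=\p_t+u\cdot\nab$. We write $x=(x',y)\in\R^{d-1}\times\R$ and let $e$ be the unit vector in the $y$ direction. Every positive function $\varrho(x)$ gives an equilibrium $(\rho,u,B)=(\varrho,0,e)$.

Set $B=e+b$ and let $z^\pm:=u\pm b$ be the Els\"asser variables. They satisfy
\begin{equation}\label{Els}
(\p_t\mp\p_y)z^\pm=-z^\mp\cdot\nab z^\pm-\nab p-(\rho-1)D_tu=:\mathcal F^\pm .
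\end{equation}
If $\rho\equiv1$, then $z^+$ and $z^-$ are Alfv\'en waves that travel in opposite directions and interact only while they overlap. If $\rho\not\equiv1$, the last term of \eqref{Els} couples them linearly: the waves are reflected, and the pressure spreads the reflection to all field lines.

Strengthening the background field does not weaken this coupling. The scaling
\begin{equation}\label{scaling}
(\rho,u,B,p)(t,x)\longmapsto(\rho,\,u/\mathsf B,\,B/\mathsf B,\,p/\mathsf B^2)(t/\mathsf B,x)
\end{equation}
turns the field $\mathsf Be$ into $e$ and makes $u$ and $b$ small for large $\mathsf B$, but it leaves the density unchanged. To decide whether a strong field prevents singularities in an inhomogeneous plasma, one must therefore study $(\varrho,0,e)$ with $\varrho-1$ large.

\subsection{An overview of earlier results}

For constant density, Bardos--Sulem--Sulem \cite{BSS} proved that localized data give global smooth solutions when the background field is strong enough. He--Xu--Yu \cite{HXY}, Cai--Lei \cite{CL} and Wei--Zhang \cite{WeiZ} gave new proofs that allow small dissipation, and \cite{HXY} also constructs scattering fields. Two-dimensional interface problems were treated by Cai--Lei \cite{CL2} and Cai \cite{Cai}.

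System \eqref{MHD} is the low Mach number limit of non-isentropic ideal MHD; see Jiang--Ju--Li \cite{JJL} and Ju--Wang--Zhang \cite{JWZ}. In that limit the density variations are of order one. For the local theory we refer to \cite{Secchi,ZF}. The introduction of Qiao--Wu--Xu--Zhai \cite{QWXZ} reports a recent extension of \cite{BSS} to the inhomogeneous system by Cai (reference [4] there). We have not been able to consult that paper, and we claim no novelty for densities close to a constant. Small density variations were also treated for elastic waves by Yin--Cui \cite{YC}. To our knowledge, there is no earlier global result for \eqref{MHD} with density variations of arbitrary size, and no criterion that decides which of the equilibria $(\varrho,0,e)$ are stable.

We give such a criterion and show that it holds generically. The starting point is an idea of Wang--Zhang \cite{WZ} from the low Mach number limit of elastodynamics, which was also used for MHD in \cite{JWZ}. The material derivative commutes with differentiation along a frozen-in field, so the directional derivative of a transported scalar is again transported. In \cite{WZ} this gains one derivative of the entropy on a short time interval. Here it controls the reflection of Alfv\'en waves for all time.

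\subsection{The main theorems}

Fix an integer $N\ge6$ and a number $\sigma\in(\frac12,\frac23)$. We write $|f|_k:=(\sum_{|\alpha|\le k}|\p_x^\alpha f|^2)^{1/2}$, a pointwise quantity. The space $H^k_\gamma$ has the norm $\|f\|_{k,\gamma}:=\|\jb x^\gamma|f|_k\|_{L^2(\R^d)}$, and $\|f\|_k:=\|f\|_{k,0}$. The equilibrium densities range over
\[
\cD:=\{\varrho:\ \varrho-1\in H^{N+1}_4,\ \inf\varrho>0\},
\]
with the topology of $H^{N+1}_4$. Let $\PP$ be the Leray projection. A {\it trapped mode} of $\varrho$ with frequency $\omega>0$ is a nonzero divergence-free field $\xi\in L^2(\R^d)$ such that
\begin{equation}\label{mode}
\p_y^2\xi+\omega^2\PP(\varrho\xi)=0 .
\end{equation}
It gives a time-periodic solution $u=\cos(\omega t)\xi$ of the linearized equations. We call $\varrho$ {\it non-trapping} if it has no trapped mode.

\begin{thm}[\textbf{Global stability and scattering}]\label{thm main}
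For $\varrho\in\cD$, the following are equivalent.
\begin{itemize}
\item[(i)] $\varrho$ is non-trapping.
\item[(ii)] There are $\eps_0,C>0$ with the following property. If $\nab\cdot u_0=\nab\cdot b_0=0$ and
\begin{equation}\label{data}
\eps:=\|\rho_0-\varrho\|_{N,4}+\big\|\jb y^\sigma|(u_0,b_0)|_N\big\|_0\le\eps_0,
\end{equation}
then \eqref{MHD} has a unique solution with data $(\rho_0,u_0,e+b_0)$ and $(\rho-1,u,b,\nab p)\in C([0,\infty);H^N)$, and
\begin{equation}\label{stab}
\sup_{t\ge0}\Big(\|\rho(t)-\varrho\|_{N,4}+\sum_\pm\big\|\jb{t\pm y}^\sigma|z^\pm(t)|_N\big\|_0\Big)\le C\eps .
\end{equation}
\end{itemize}
In this case, for $\eps_0$ small enough, each solution has limits $\rho_\infty$ and $z^\pm_\infty$ such that
\begin{equation}\label{scat}
\|\rho(t)-\rho_\infty\|_{N-1,2}\le C\eps\jb t^{\frac12-\sigma},\qquad
\lim_{t\to\infty}\big\|\jb y^\sigma|z^\pm(t,\cdot\mp te)-z^\pm_\infty|_{N-1}\big\|_0=0 .
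\end{equation}
\end{thm}

The second theorem shows that condition (i) is generic and that it does not restrict the size of $\varrho$.

\begin{thm}[\textbf{Non-trapping densities}]\label{thm generic}
\leavevmode
\begin{itemize}
\item[(a)] The non-trapping densities form an open dense subset of $\cD$.
\item[(b)] Let $V\in H^{N+1}$ have compact support, and let $I$ be the open interval of all $\lambda$ with $1+\lambda V\in\cD$. Then $1+\lambda V$ is non-trapping for all $\lambda\in I$ outside a set with no accumulation point in $I$.
\item[(c)] Every $\varrho\in\cD$ with $2\varrho+x\cdot\nab\varrho>0$ on $\R^d$ is non-trapping.
\end{itemize}
\end{thm}

Theorem \ref{thm main} with $\varrho=\rho_0$ and the scaling \eqref{scaling} give the following consequence.

\begin{cor}[\textbf{Large data in a strong field}]
Let $\rho_0\in\cD$ be non-trapping, and let $u_0,b_0$ be divergence free with $A:=\|\jb y^\sigma|(u_0,b_0)|_N\|_0<\infty$. For every $\mathsf B>A/\eps_0(\rho_0)$, the solution of \eqref{MHD} with data $(\rho_0,u_0,\mathsf Be+b_0)$ is global.
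\end{cor}

\begin{rmk}[Arbitrary contrast]
Let $g\in C_c^\infty((0,\infty))$ satisfy $g<2$, and put $\varrho(x)=\exp\int_{|x|}^\infty g(s)s^{-1}\dd s$. Then $2\varrho+x\cdot\nab\varrho=(2-g(|x|))\varrho>0$, and $\varrho(0)$ can be any positive number. Thus (c) covers arbitrarily heavy cores and arbitrarily light cavities.
\end{rmk}

\begin{rmk}[The exceptional set]
We do not decide whether some $\varrho\in\cD$ actually has a trapped mode. For such a density, Theorem \ref{thm main} says that (ii) fails. It does not say that solutions blow up.
\end{rmk}

\subsection{Organization of the paper}
Section \ref{sect strategy} explains the two observations. Section \ref{sect energy} proves weighted energy estimates, valid for every $\varrho\in\cD$, up to a local error of order zero. Section \ref{sect decay} removes this error and proves Theorem \ref{thm main}. Theorem \ref{thm generic} is proved in Section \ref{sect generic}. Auxiliary facts are collected in Appendix \ref{sect app}.

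\subsection*{List of Notations}
\begin{itemize}
\item (Brackets) $\jb s:=(1+|s|^2)^{1/2}$, and $(\cdot,\cdot)$ is the $L^2(\R^d)$ inner product.
\item (Space-time) $L^2_T:=L^2((0,T)\times\R^d)$, $s_\pm:=t\pm y$ and $z:=(z^+,z^-)$.
\item (Operators) $\p_B:=B\cdot\nab$ and $\QQ:=\Id-\PP=\nab\Delta^{-1}\nab\cdot$. The fundamental solution of $\Delta$ is $\Gamma$.
\item (A bounded increasing function) $\chi(s):=\int_{-\infty}^s\jb{s'}^{-2\sigma}\dd s'$.
\item (Constants) Implicit constants may depend on $d,N,\sigma,\varrho$, but not on $T$.
\end{itemize}

\section{Difficulties and strategies}\label{sect strategy}

For constant density one estimates $z^+$ and $z^-$ separately, with the weights $\jb{s_+}^\sigma$ and $\jb{s_-}^\sigma$. In our setting the term $(\rho-1)D_tu$ is as large as the quantity being estimated, at every order of differentiation. It also contributes a linear nonlocal term to the pressure.

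\subsection{Observation 1: The reflection coefficient is frozen in}

The induction equation is equivalent to
\begin{equation}\label{comm}
[D_t,\p_B]=(D_tB-B\cdot\nab u)\cdot\nab=0 .
\end{equation}
As for the entropy in \cite{WZ}, it follows that $\ell:=\p_B\log\rho$ is transported. This function is the coefficient of the source term in the balance law for cross helicity. By \eqref{comm} there is also a coordinate $\phi$ with $D_t\phi=0$ and $\p_B\phi=1$. Hence an inequality of the form $\p_B\mu\ge C|\ell|\mu$, with $\mu=\mu(\phi)$, holds for all time once it holds at $t=0$. The cross helicity weighted by $\mu$ then gives a Morawetz-type estimate, however large $\ell$ is. We combine it with weights in $t\pm\phi$, in the spirit of \cite{HXY}, and with Alinhac's ghost weight \cite{Alinhac} as used in \cite{CL}.

\subsection{Observation 2: Structure of the commutators and of the pressure}

Applying $\p^\alpha$ to the momentum equation produces the large top-order terms $\alpha_i(\p_i\log\rho)\,\p^{\alpha-e_i}\p_yb$. The term with $i=d$ is $\alpha_d\ell\,\p^\alpha b$ up to a quadratic error, and the weight $\rho^{-\alpha_d}$ removes it from the energy identity. Every other term contains one more $y$-derivative than $\p^\alpha$. So we can argue by downward induction on $\alpha_d$.

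The pressure is one derivative better than it appears. For a scalar $a$ and a divergence-free field $H$,
\begin{equation}\label{gain}
\QQ(a\,\p_yH)=\QQ\big((H\cdot\nab a)e-(\p_ya)H\big),
\end{equation}
because both fields have divergence $\nab a\cdot\p_yH$. Take $a:=1-\rho^{-1}$, divide the momentum equation by $\rho$ and apply $\QQ$. This gives
\begin{align}
\QQ(\rho^{-1}\nab p)&=\QQ(\cG-z^-\cdot\nab z^+),\qquad \cG:=(\p_ya)b-(b\cdot\nab a)e-a\,b\cdot\nab b,\label{p1}\\
\nab p&=\QQ(\cG+a\nab p)-\nab\Delta^{-1}\p_i\p_j(z^-_iz^+_j).\label{p2}
\end{align}
The linear part of $\cG$ contains no derivative of $b$.

After these reductions only a local $L^2$ norm of $z$ remains, and we bound it by the limiting absorption method of Agmon \cite{Agmon}. Combining a high-frequency estimate with a spectral condition is familiar for wave equations \cite{MST}, and absence of eigenvalues also underlies the decay of acoustic waves in \cite{MS}. One difficulty is specific to Alfv\'en waves: the free resolvent does not smooth in $x'$, so the density is not a compact perturbation. We obtain the Fredholm property from the stationary form of the multiplier in Observation 1.

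\section{Uniform energy estimates}\label{sect energy}

Let $\varrho\in\cD$ be arbitrary, and consider a solution on $[0,T]$ given by Lemma \ref{lem local}. Put
\[
w:=\jb{s_+}^\sigma\jb{s_-}^\sigma,\qquad \Omega:=\min\{w,\jb t^\sigma\jb y^\sigma\}.
\]
For a pair $Z=(Z^+,Z^-)$ and a function $F$, define
\begin{align*}
\|Z\|_\cX&:=\sum_\pm\Big(\sup_{t\le T}\|\jb{s_\pm}^\sigma Z^\pm\|_0+\sup_{c\in\R}\big\|\jb{s_\pm}^\sigma\big(\jb{y-c}^{-\sigma}+\jb{s_\mp-c}^{-\sigma}\big)Z^\pm\big\|_{L^2_T}\Big),\\
\|F\|_\cY&:=\|\Omega F\|_{L^2_T},\qquad \|F\|_{\cL^k}:=\big\|\jb t^\sigma\jb x^{-2}|F|_k\big\|_{L^2_T}.
\end{align*}
The weights satisfy
\begin{equation}\label{weights}
\jb t^\sigma\le\Omega,\qquad
\jb{s_\pm}^\sigma\lesssim\Omega\big(\jb{s_\mp}^{-\sigma}+\jb y^{-\sigma}+\jb t^{-\sigma}\big),\qquad
\jb t^\sigma\jb x^{-2}\lesssim\jb{s_\pm}^\sigma\jb y^{-\sigma}.
\end{equation}
Since $2\sigma>1$, these inequalities imply
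\begin{equation}\label{dual}
\begin{gathered}
\int_0^T\!\!\int\jb{s_\pm}^{2\sigma}|F||Z^\pm|\dd x\dd t\lesssim\|F\|_\cY\|Z\|_\cX,\\
\|Z\|_{\cL^0}\lesssim\|Z\|_\cX,\qquad
\|\jb x^{-4}F\|_\cY\le\|F\|_{\cL^0}\le\|F\|_\cY .
\end{gathered}
\end{equation}
Our energy is $X=X(T):=\sum_{|\alpha|\le N}\|\p^\alpha z\|_\cX$. With $\eps$ as in \eqref{data}, we assume
\begin{equation}\label{boot}
\eps+X\le\delta_0
\end{equation}
for a small constant $\delta_0=\delta_0(\varrho)$. In particular $\rho$, being transported, lies between two positive constants. The aim of this section is the following estimate.

\begin{prop}\label{prop high}
Under \eqref{boot}, we have $X\lesssim\eps+X^2+\|z\|_{\cL^0}$.
\end{prop}

\subsection{Frozen-in quantities and estimates of the density}

On the slab $\Sigma_c:=\{|y-c|\le2\}$ we have $\jb{s_\pm}\simeq\jb{t\pm c}$. The Cauchy--Schwarz inequality in $t$ therefore gives
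\begin{equation}\label{L1}
\sup_{c\in\R}\int_0^T\|u(t)\|_{H^N(\Sigma_c)}\dd t\lesssim X .
\end{equation}

\begin{lem}\label{lem phi}
There is a function $\phi(t,x)$ such that
\[
D_t\phi=0,\qquad\p_B\phi=1,\qquad|\phi-y|\le1,\qquad|\nab\phi|\le2 .
\]
Moreover, there is $C_0=C_0(\varrho)\ge1$ such that $\ell=\p_B\log\rho$ satisfies
\begin{equation}\label{frozen}
|\rho-1|+|\ell|\le C_0\jb\phi^{-4}\quad\text{in }[0,T]\times\R^d .
\end{equation}
\end{lem}
\begin{proof}
Let $\psi$ solve $(1+b_{0,d})\p_y\psi+b_0'\cdot\nab_{x'}\psi=-b_{0,d}$ with $\psi|_{y=0}=0$. This is a transport equation with $y$ as time, and $\int\sup_{x'}|b_0|_1\dd y\lesssim\eps$. Hence $|\psi|+|\nab_{x'}\psi|\lesssim\eps$, and the equation gives $|\p_y\psi|\lesssim\eps$. The function $\phi_0:=y+\psi$ satisfies $(e+b_0)\cdot\nab\phi_0=1$. Let $\phi$ be transported from $\phi_0$. By \eqref{comm}, $\p_B\phi=1$ for all $t$.

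As long as a particle starting at height $c$ stays in $\Sigma_c$, \eqref{L1} gives $\int|u|_1\dd t\lesssim X$ along its path. So the particle never leaves $\Sigma_c$. The bounds on $\phi$ follow from $D_t(\phi-y)=-u_d$ and $D_t\p_i\phi=-\p_iu\cdot\nab\phi$.

Inequality \eqref{frozen} holds at $t=0$ by Sobolev embedding. It persists because $\rho$, $\phi$ and, by \eqref{comm}, $\ell$ are all transported.
\end{proof}

\begin{lem}\label{lem rho}
We have $\sup_{t\le T}\|\rho-\varrho\|_{N,4}\lesssim\eps+X$. In particular $\|\rho-1\|_{N,4}+\|1-\rho^{-1}\|_{N,4}\lesssim1$.
\end{lem}
\begin{proof}
The function $r:=\rho-\varrho$ solves $D_tr=-u\cdot\nab\varrho$. For $|\alpha|\le N$ and $k\in\mathbb Z$, the product estimate \eqref{product} on $\Sigma_k$ gives
\begin{equation}\label{layer}
\|D_t(\jb x^4\p^\alpha r)\|_{L^2(\Sigma_k)}\lesssim\|u\|_{H^N(\Sigma_k)}\big(\|\jb x^4|r|_N\|_{L^2(\Sigma_k)}+V_k\big),
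\end{equation}
where $V_k:=\|\jb x^4|\nab\varrho|_N\|_{L^2(\Sigma_k)}$ is square summable. The layers $S_k(t):=\{k\le\phi<k+1\}$ move with the volume-preserving flow of $u$, and $S_k\subset\Sigma_k\subset\bigcup_{|k'-k|\le3}S_{k'}$.

Put $r_k(t):=\|\jb x^4|r|_N\|_{L^2(S_k(t))}$ and $r_k^*:=\sup_{t\le T}r_k(t)$, and integrate along particle paths. Since $r\in L^\infty(0,T;H^N_4)$, \eqref{layer} and Minkowski's inequality show that $(r_k^*)$ is square summable. By \eqref{L1} and \eqref{layer},
\[
r_k^*\le r_k(0)+CX\Big(V_k+\sum_{|k'-k|\le3}r_{k'}^*\Big).
\]
Take the square sum over $k$ and absorb the last term.
\end{proof}

\subsection{Weighted $L^2$ estimate}

\begin{prop}\label{prop L2}
Let $0\le j\le N$. Suppose that $U,H$ are divergence free, $\jb y^\sigma(U,H)\in C([0,T];L^2)$, $P\in L^2(0,T;H^1)$, and
\begin{equation}\label{lin}
\rho D_tU-\p_BH+j\ell H+\nab P=F,\qquad D_tH-\p_BU=G .
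\end{equation}
Then $Z^\pm:=U\pm H$ satisfy
\[
\|Z\|_\cX\lesssim\|\jb y^\sigma Z(0)\|_0+\sum_\pm\|F\pm G\|_\cY+\|P\|_\cY .
\]
\end{prop}
\begin{proof}
{\bf Step 1: Energy and cross helicity.} Put $\tilde F:=F-\nab P$ and
\[
\fe:=\tfrac12(\rho|U|^2+|H|^2),\qquad\mathfrak r:=\tfrac12\big((1-j)\rho|U|^2+j|H|^2\big),
\]
so that $|\mathfrak r|\le N\fe$. Since $D_t\rho=0$ and $\p_B\rho=\ell\rho$, equations \eqref{lin} give
\begin{align*}
D_t(\rho^{-j}\fe)-\p_B(\rho^{-j}U\cdot H)&=\rho^{-j}(\tilde F\cdot U+G\cdot H),\\
D_t(\rho^{1-j}U\cdot H)-\p_B(\rho^{-j}\fe)+\rho^{-j}\ell\,\mathfrak r&=\rho^{-j}(\tilde F\cdot H+\rho\,G\cdot U).
\end{align*}
The coefficients are Lipschitz, so these identities hold in the sense of distributions by Friedrichs' lemma. Given weights $h_\pm$, multiply the first identity by $f:=h_++h_-$ and the second by $g:=h_+-h_-$. With $q_\pm:=(-D_t\pm\p_B)h_\pm$ we obtain
\begin{equation}\label{identity}
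\frac{\dd}{\dd t}\int\rho^{-j}\mathcal E\dd x+\int\rho^{-j}\mathcal B\dd x=\int\rho^{-j}\Big(\sum_\pm h_\pm(\tilde F\pm G)\cdot Z^\pm+(\rho-1)g\,G\cdot U\Big)\dd x,
\end{equation}
where
\begin{align*}
\mathcal E&=f\fe+g\rho\,U\cdot H,\\
\mathcal B&=(q_++q_-)\fe+(q_+-q_-)U\cdot H+(1-\rho)(D_tg)U\cdot H+g\ell\,\mathfrak r .
\end{align*}

{\bf Step 2: Choice of the weights.} Fix $c\in\R$. No constant below depends on $c$. Let
\[
\mu=\mu(\phi):=\kappa\exp\big(2NC_0[\chi(\phi)+\chi(\phi-c)]\big),
\]
where $\kappa>0$ is so small that $\mu\max\{1,\sqrt\rho\}\le\frac12$. By \eqref{frozen},
\begin{equation}\label{mu}
\mu'\ge2N|\ell|\mu,\qquad\mu'\simeq\jb\phi^{-2\sigma}+\jb{\phi-c}^{-2\sigma}.
\end{equation}
For a constant $M\ge1$ to be chosen, let
\[
\theta_\pm:=\big(M^2+(t\pm\phi)^2\big)^\sigma,\qquad\theta:=\min\{\theta_+,\theta_-\},\qquad h_\pm:=\theta_\pm\big(1\pm\mu+M^{-1}\chi(c-t\pm\phi)\big).
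\]
Since $D_t\phi=0$ and $\p_B\phi=1$, we have exactly
\[
q_\pm=\theta_\pm\big(\mu'+2M^{-1}\jb{t\mp\phi-c}^{-2\sigma}\big).
\]
Write $h_\pm=(1\pm\mu)\theta+\tilde h_\pm$ and $q_\pm=\mu'\theta+\tilde q_\pm$. Then $\tilde h_\pm,\tilde q_\pm\ge0$. From $\theta_\pm\le(1+2|\phi|/M)^{2\sigma}\theta$ and $|D_t\theta_\pm|\le\theta_\pm/M$ we get
\[
\tilde h_\pm+\tilde q_\pm+|D_th_\pm|\le CM^{-1}\jb\phi^{2\sigma}\theta,
\]
with $C$ independent of $M$. Both $\fe\pm U\cdot H$ and $\fe\pm\rho\,U\cdot H$ equal $\frac12|Z^\pm|^2+O(|\rho-1|\fe)$. Using \eqref{frozen} and $2\sigma-4\le-2\sigma$, we find
\begin{align*}
\mathcal E&=2\theta(\fe+\mu\rho\,U\cdot H)+\tfrac12\sum_\pm\tilde h_\pm|Z^\pm|^2+O\big(M^{-1}\jb\phi^{-2\sigma}\theta\fe\big),\\
\mathcal B&=2\theta(\mu'\fe+\mu\ell\,\mathfrak r)+\tfrac12\sum_\pm\tilde q_\pm|Z^\pm|^2+O\big(M^{-1}\jb\phi^{-2\sigma}\theta\fe\big).
\end{align*}
By the choice of $\kappa$ and by \eqref{mu}, the first terms on the right are at least $\theta\fe$ and $\mu'\theta\fe$. Fix $M$ so large that the errors are at most half of these lower bounds. Since $\fe\simeq|Z^+|^2+|Z^-|^2$ and $|\phi-y|\le1$, it follows that
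\[
\mathcal E\simeq\sum_\pm\jb{s_\pm}^{2\sigma}|Z^\pm|^2,\qquad
\mathcal B\gtrsim\sum_\pm\jb{s_\pm}^{2\sigma}\big(\jb{y-c}^{-2\sigma}+\jb{s_\mp-c}^{-2\sigma}\big)|Z^\pm|^2 .
\]

{\bf Step 3: The source terms.} As $\nab\cdot Z^\pm=0$, the pressure contributes $\sum_\pm\int P\,Z^\pm\cdot\nab(\rho^{-j}h_\pm)\dd x$ to \eqref{identity}. (To justify \eqref{identity} for the unbounded weights $h_\pm$, insert a cutoff at $|x|\sim n$, integrate the pressure term by parts, and let $n\to\infty$.) Lemmas \ref{lem phi} and \ref{lem rho} give $|\nab(\rho^{-j}h_\pm)|\lesssim\jb{s_\pm}^{2\sigma}$. Hence the terms containing $P$ and $F\pm G$ are bounded by \eqref{dual}.

For the last term, use both $\theta_\pm^{1/2}\lesssim\jb t^\sigma\jb y^\sigma$ and $\theta_\pm^{1/2}\lesssim\jb y^\sigma\theta^{1/2}$. Since $|\rho-1|\lesssim\jb x^{-4}$ and $3\sigma<2$,
\[
|(\rho-1)g\,G\cdot U|\lesssim\big(\jb t^\sigma\jb x^{-2}|G|\big)\big(\jb y^{-\sigma}\theta^{1/2}|U|\big).
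\]
The integral of this is $O(\|G\|_{\cL^0}\|Z\|_\cX)$, and $\|G\|_{\cL^0}\le\sum_\pm\|F\pm G\|_\cY$. Integrate \eqref{identity} in time, take the supremum over $t$ and $c$, and divide by $\|Z\|_\cX$.
\end{proof}

\subsection{Control of the pressure and of wave interactions}

\begin{lem}\label{lem free}
Let $(\p_t\mp\p_y)Z=F$ on $[0,T]$ with $Z(0)=Z_0$. There is a function $A$ on $\R$ such that
\[
\|Z(t,\cdot,y)\|_{L^2(\R^{d-1})}\le A(s_\pm),\qquad
\|Z\|_{\cL^0}\lesssim\|\jb s^\sigma A\|_{L^2(\R)}\lesssim\|\jb y^\sigma Z_0\|_0+\|F\|_\cY .
\]
\end{lem}
\begin{proof}
Take $A(s):=\|Z_0(\cdot,\pm s)\|_{L^2}+\int_0^T\|F(t,\cdot,\pm(s-t))\|_{L^2}\dd t$. On the line $s_\pm=s$, the functions $\jb{s_\mp}^{-\sigma}$, $\jb y^{-\sigma}$ and $\jb t^{-\sigma}$ are square integrable in $t$, uniformly in $s$. So the bound for $A$ follows from the second inequality of \eqref{weights} and the Cauchy--Schwarz inequality. The bound for $\|Z\|_{\cL^0}$ follows from the third inequality of \eqref{weights}.
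\end{proof}

The interaction of the two wave families is measured by
\[
\cN:=\sum\big\|w\,|\p^\beta z^+||\p^{\beta'}z^-|\big\|_{L^2_T},
\]
where the sum is over $|\beta|,|\beta'|\le N$ with $|\beta|+|\beta'|\le N+1$. It is finite by Sobolev embedding, because $T<\infty$.

\begin{lem}\label{lem pressure}
With $\mathcal F^\pm$ as in \eqref{Els},
\[
\cN\lesssim X^2,\qquad\big\||\nab p|_{N-1}\big\|_\cY\lesssim\|z\|_{\cL^{N-1}}+X^2,\qquad\big\||\mathcal F^\pm|_{N-1}\big\|_\cY+\|\p_tz\|_{\cL^0}\lesssim X .
\]
\end{lem}
\begin{proof}
By \eqref{product} and Lemma \ref{lem rho}, $\|\cG\|_{N-1,2}\lesssim\|b\|_{N-1,-2}$. We apply Lemma \ref{lem elliptic} to \eqref{p1} and use Lemma \ref{lem CZ}(a):
\[
\|\QQ(\cG+a\nab p)\|_{N-1,\sigma}\lesssim\|\cG\|_{N-1,2}+\|\nab p\|_{N-1}\lesssim\|b\|_{N-1,-2}+\|z^-\cdot\nab z^+\|_{N-1}.
\]
Multiply by $\jb t^\sigma$, which is at most $w$, and take the $L^2$ norm in time. The last term of \eqref{p2} is estimated with the weight $w$ by Lemma \ref{lem CZ}(b). We obtain
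\begin{equation}\label{p3}
\big\||\nab p|_{N-1}\big\|_\cY\lesssim\|z\|_{\cL^{N-1}}+\cN .
\end{equation}
Since $D_tu=\rho^{-1}(\p_Bb-\nab p)$, this gives $\|D_tu\|_{\cL^{N-1}}\lesssim X+\cN$, and then $\||\mathcal F^\pm|_{N-1}\|_\cY\lesssim X+\cN$.

Apply Lemma \ref{lem free} to $\p^\alpha z^\pm$ for $|\alpha|\le N-1$. It yields functions $A_\pm$ with
\[
\big\||z^\pm|_{N-1}(t,\cdot,y)\big\|_{L^2(\R^{d-1})}\le A_\pm(s_\pm),\qquad\|\jb s^\sigma A_\pm\|_{L^2}\lesssim X+\cN .
\]
Since $N\ge6$, each term of $\cN$ has a factor with at most $N-3$ derivatives, say $\p^{\beta'}z^-$. Sobolev embedding on a slab gives $|\p^{\beta'}z^-|^2\lesssim\int_{|s-s_-|\le1}A_-(s)^2\dd s$. By Fubini's theorem, the square of that term is bounded by a multiple of
\[
\int_\R\jb s^{2\sigma}A_-(s)^2\Big(\iint_{|s_--s|\le1}\jb{s_+}^{2\sigma}|z^+|_N^2\dd x\dd t\Big)\dd s\lesssim(X+\cN)^2X^2 .
\]
Thus $\cN\lesssim X(X+\cN)$, and \eqref{boot} gives $\cN\lesssim X^2$. The other bounds follow from \eqref{p3}, \eqref{Els} and \eqref{dual}.
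\end{proof}

\subsection{Estimates of higher derivatives}

\begin{proof}[Proof of Proposition \ref{prop high}]
Let $|\alpha|\le N$ and $j:=\alpha_d$. Put $\cC(v,\tilde v):=\p^\alpha(v\cdot\nab\tilde v)-v\cdot\nab\p^\alpha\tilde v$ and $L:=\|z\|_{\cL^{N-1}}+X^2$. For $\alpha\ne0$, the fields $U=\p^\alpha u$ and $H=\p^\alpha b$ solve \eqref{lin} with $P=\p^\alpha p$ and
\[
F\pm G=-\cC(z^\mp,z^\pm)-(\rho-1)\cC(u,u)+\mathcal R,\qquad\mathcal R:=j\ell H-[\p^\alpha,\rho]D_tu .
\]
For $\alpha=0$ we take $P=0$, $G=0$ and $F=-\nab p$. In both cases the pressure terms are $O(L)$ in $\cY$ by Lemma \ref{lem pressure}. Moreover
\[
\|\cC(z^\mp,z^\pm)\|_\cY\lesssim\cN\lesssim X^2,\qquad\|(\rho-1)\cC(u,u)\|_\cY\lesssim\sup_t\|u\|_N\,\|u\|_{\cL^N}\lesssim X^2 .
\]

To estimate $\mathcal R$, write $D_tu=\rho^{-1}\p_yb+\mathcal Z$ with $\mathcal Z:=\rho^{-1}(b\cdot\nab b-\nab p)$. By \eqref{product} and Lemmas \ref{lem rho} and \ref{lem pressure},
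$\|[\p^\alpha,\rho]\mathcal Z\|_\cY\lesssim\|\mathcal Z\|_{\cL^{N-1}}\lesssim L$. Next,
\[
[\p^\alpha,\rho](\rho^{-1}\p_yb)=-\rho[\p^\alpha,\rho^{-1}]\p_yb=\sum_{i=1}^d\alpha_i(\p_i\log\rho)\,\p^{\alpha-e_i+e_d}b+\mathcal R' .
\]
Every term of $\mathcal R'$ has at least two derivatives on $\rho^{-1}$. So \eqref{product} with $k=N-2$ gives $\|\mathcal R'\|_{0,2}\lesssim\|b\|_{N-1,-2}$, and $\|\mathcal R'\|_\cY\lesssim L$. The term with $i=d$ equals $j\ell H-j(b\cdot\nab\log\rho)H$. Its first part cancels in $\mathcal R$, and its second part is $O(X^2)$ in $\cY$. For the terms with $i<d$ we use $|\nab\rho|\lesssim\jb x^{-4}$ and \eqref{dual}. Proposition \ref{prop L2} now gives
\[
\|\p^\alpha z\|_\cX\lesssim\eps+L+\sum_{|\beta|=|\alpha|,\ \beta_d=\alpha_d+1}\|\p^\beta z\|_\cX .
\]
The sum is empty when $\alpha_d=|\alpha|$. Downward induction on $\alpha_d$ yields $X\lesssim\eps+L$. Finally, interpolation gives $\|z\|_{\cL^{N-1}}\le\delta X+C_\delta\|z\|_{\cL^0}$ for every $\delta>0$, and we absorb the term $\delta X$.
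\end{proof}

\section{Local energy decay and global stability}\label{sect decay}

\subsection{The limiting absorption principle}

In this subsection all fields are complex valued. Let $V:=\varrho-1$ and $\cH:=H^0_{-2}$. Multiplication by $V$ is bounded from $\cH$ to $H^0_2$. The operators $\mathcal T_\pm(t):=\exp(\pm t\p_y)\PP$ satisfy
\begin{equation}\label{kernel}
\|\mathcal T_\pm(t)\|_{H^0_2\to\cH}\lesssim\jb t^{-2},\qquad t\ge0 .
\end{equation}
To see this, let $t\ge1$ and cut off both the input and the output to $\{|x|\le t/4\}$. The discarded parts are $O(t^{-2})$ because of the weights. The remaining operator has kernel $-\nab^2\Gamma(x\pm te-\tilde x)=O(t^{-d})$, and $\jb x^{-2}\in L^2(\R^d)$.

By \eqref{kernel}, the Laplace transforms
\[
R_\pm(\tau):=\int_0^\infty\exp(-\tau t)\mathcal T_\pm(t)\dd t:\ H^0_2\to\cH
\]
are uniformly bounded and uniformly $\frac34$-H\"older continuous in norm on $\{\re\tau\ge0\}$. For $\re\tau>0$ they are holomorphic, $R_\pm=(\tau\mp\p_y)^{-1}\PP$, and $R:=\frac12(R_++R_-)=\tau(\tau^2-\p_y^2)^{-1}\PP$. Define
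\[
\cA(\tau)=\cA_\varrho(\tau):=\Id+\tau R(\tau)V:\ \cH\to\cH,\qquad\re\tau\ge0 .
\]
This operator depends continuously on $(\varrho,\tau)$, and $\cA(0)=\Id$.

\begin{lem}\label{lem Fredholm}
The operator $\cA(\tau)$ is Fredholm of index zero for $\re\tau\ge0$, and invertible for $\re\tau>0$. For every compact set $\mathcal K\subset\cD$ there is $C$ such that $\cA_\varrho(\tau)$ is invertible and $\|\cA_\varrho(\tau)^{-1}\|\le C|\tau|$ whenever $\varrho\in\mathcal K$, $\re\tau\ge0$ and $|\tau|\ge C$.
\end{lem}
\begin{proof}
All constants in this proof are uniform for $\varrho\in\mathcal K$.

{\bf Step 1: The stationary multiplier.} Let $\re\tau>0$, $v\in\cH$ and $g:=\cA(\tau)v$. Put
\[
U:=v-g=-\tau RVv,\qquad H:=\tau^{-1}\p_yU,\qquad\Pi:=-\tau\QQ Vv,\qquad F:=-\tau Vg .
\]
The fields $U,H$ are divergence free, they lie in $L^2$ together with $\p_yU,\p_yH$, and
\begin{equation}\label{stat}
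\tau\varrho U-\p_yH+\Pi=F,\qquad\tau H-\p_yU=0 .
\end{equation}
Pairing these equations with $U$ and $H$ gives
\begin{equation}\label{stat en}
\re\tau\int(\varrho|U|^2+|H|^2)\dd x=\re(F,U).
\end{equation}
Let $m(y):=\exp(\Lambda\chi(y))$, with $\Lambda\ge1$ so large that $\p_y(m\varrho)\gtrsim\jb y^{-2\sigma}$. Pairing \eqref{stat} with $mH$ and $m\varrho U$ gives
\[
2\re\tau\,\re(m\varrho U,H)+\frac12\int\big(m'|H|^2+\p_y(m\varrho)|U|^2\big)\dd x=\re(F-\Pi,mH).
\]
The first term is controlled by \eqref{stat en}. Let $J:=(1-\Delta)^{-1}$. Since $\Pi$ is a gradient, $\Pi=J\Pi-\nab(\nab\cdot J\Pi)$, and so
$(\Pi,mH)=(J\Pi,mH)+(\nab\cdot J\Pi,m'H_d)$. It follows that
\begin{equation}\label{Y}
Y:=\|\jb y^{-\sigma}(U,H)\|_0\lesssim|\tau|\|g\|_\cH+\|J\Pi\|_{1,\sigma}.
\end{equation}

{\bf Step 2: The Fredholm property.} Since $\|v\|_\cH\le\|g\|_\cH+Y$, we obtain
\[
\|v\|_\cH\lesssim\jb\tau\|\cA(\tau)v\|_\cH+|\tau|\|J\QQ Vv\|_{1,\sigma}.
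\]
By continuity this holds for $\re\tau\ge0$. The map $\QQ V:\cH\to H^0_{3/4}$ is bounded by Lemma \ref{lem CZ}(a). The map $J:H^0_{3/4}\to H^1_\sigma$ is compact, because it factors through $H^2_{3/4}$. Hence $\cA(\tau)$ has closed range and finite-dimensional kernel. The index of such operators is locally constant \cite[Theorem IV.5.17]{Kato}, and it vanishes at $\tau=0$. For $\re\tau>0$, \eqref{stat en} shows that $\cA(\tau)$ is injective.

{\bf Step 3: High frequencies.} We claim that $Y\le C|\tau|\|g\|_\cH$ for $\re\tau>0$ and $|\tau|\ge C$. This gives $\|v\|_\cH\lesssim|\tau|\|\cA(\tau)v\|_\cH$, also on the imaginary axis by continuity, and proves the lemma.

If the claim fails, there are sequences with $\varrho_n\to\varrho$ in $\mathcal K$, $|\tau_n|\to\infty$, $Y_n=1$ and $|\tau_n|\|g_n\|_\cH\to0$. Then $H_n=\tau_n^{-1}\p_yU_n\to0$ in distributions. Let $a_n:=1-\varrho_n^{-1}$. By \eqref{stat} and \eqref{gain},
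\[
\QQ(\varrho_n^{-1}\Pi_n)=\QQ G_n,\qquad G_n:=\varrho_n^{-1}F_n+(\p_ya_n)H_n-(H_n\cdot\nab a_n)e .
\]
The sequence $G_n$ is bounded in $H^0_2$ and tends weakly to zero. By Lemma \ref{lem elliptic}, $\Pi_n$ is bounded in $L^2$. Hence $\Pi_n=\QQ(G_n+a_n\Pi_n)$ is bounded in $H^0_{3/4}$. Any weak limit point $\Pi$ is a gradient with $\QQ(\varrho^{-1}\Pi)=0$, so $\Pi=0$. By compactness $\|J\Pi_n\|_{1,\sigma}\to0$, which contradicts \eqref{Y}.
\end{proof}

\begin{lem}\label{lem kernel}
For $\omega\in\R\setminus\{0\}$, the nonzero elements of $\ker\cA(i\omega)$ are exactly the trapped modes with frequency $|\omega|$.
\end{lem}
\begin{proof}
Let $\tau=\delta+i\omega$ with $\delta\downarrow0$, and let $\eta$ be the Fourier variable dual to $y$. Note that $|\tau^2+\eta^2|\ge|\eta^2-\omega^2|$.

If $\xi$ is a trapped mode, then $\PP V\xi=-\omega^{-2}(\p_y^2+\omega^2)\xi$. So $\cA(\tau)\xi$ is obtained from $\xi$ by the multiplier
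\[
1+\frac{\tau^2(\eta^2-\omega^2)}{\omega^2(\tau^2+\eta^2)} .
\]
This multiplier is bounded and tends to zero almost everywhere. Hence $\cA(i\omega)\xi=0$.

Conversely, let $\cA(i\omega)v=0$. Put $G:=Vv\in H^0_2$, and let $\Phi(\eta)\in L^2(\R^{d-1})$ be the unitary Fourier transform of $\PP G$ at height $\eta$. The map $\Phi$ is Lipschitz near $\pm\omega$. Indeed, $\int\jb y\|G(\cdot,y)\|_{L^2}\dd y<\infty$, and the $\eta$-derivative of the symbol of $\PP$ is $O(1/|\eta|)$. The number $\int V|v|^2\dd x=-i\omega(R(i\omega)G,G)$ is real. Therefore
\[
0=\lim_{\delta\downarrow0}\re(R(\tau)G,G)=\lim_{\delta\downarrow0}\frac12\sum_\pm\int\frac{\delta\,\|\Phi(\eta)\|^2}{\delta^2+(\omega\mp\eta)^2}\dd\eta=\frac\pi2\sum_\pm\|\Phi(\pm\omega)\|^2 .
\]
It follows that $\Phi(\eta)/(\eta^2-\omega^2)$ is square integrable. By dominated convergence, the limit
$v=-\lim\tau^2(\tau^2-\p_y^2)^{-1}\PP G$ exists in $L^2$. Thus $v\in L^2$ is divergence free and $-(\omega^2+\p_y^2)v=\omega^2\PP Vv$, which is \eqref{mode}.
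\end{proof}

Lemmas \ref{lem Fredholm} and \ref{lem kernel}, together with the continuity of $\cA$, show that for non-trapping $\varrho$
\begin{equation}\label{resolvent}
\|\cA(\tau)^{-1}\|\lesssim\jb\tau\qquad\text{for all }\re\tau\ge0 .
\end{equation}

\subsection{Estimate of the local term}

\begin{prop}\label{prop low}
Let $\varrho$ be non-trapping and assume \eqref{boot}. For every $\delta>0$ there is $C_\delta$, independent of $T$, such that $\|z\|_{\cL^0}\le\delta X+C_\delta(\eps+X^2)$.
\end{prop}
\begin{proof}
Let $v^\pm:=z^\pm-\exp(-t)z^\pm(0)$ and $v:=\frac12(v^++v^-)$. Applying $\PP$ to \eqref{Els} gives
\[
(\p_t\mp\p_y)v^\pm+\PP(V\p_tv)=F^\pm,\qquad v^\pm(0)=0,
\]
where
\[
F^\pm=-\PP(z^\mp\cdot\nab z^\pm)-\PP\big((\rho-\varrho)\p_tu+(\rho-1)u\cdot\nab u\big)+\exp(-t)\big((1\pm\p_y)z^\pm(0)+\PP(Vu_0)\big).
\]
By Lemmas \ref{lem CZ}, \ref{lem rho} and \ref{lem pressure}, the three terms have $\cY$ norms $O(\cN)$, $O((\eps+X)X)$ and $O(\eps)$. Duhamel's formula and Lemma \ref{lem free} give
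\begin{equation}\label{Volterra}
v^\pm(t)+\int_0^t\mathcal T_\pm(t-t')V\p_tv(t')\dd t'=g^\pm(t)\quad(0\le t\le T),\qquad\|g^\pm\|_{\cL^0}\lesssim\eps+X^2 .
\end{equation}

Extend $v^\pm$ to compactly supported Lipschitz functions from $[0,\infty)$ to $L^2$, and define $g^\pm$ for $t>T$ by \eqref{Volterra}. Then $g^\pm\in L^2(\R_+;\cH)$ by \eqref{kernel}. Take Laplace transforms and average the two equations. This gives $\cA\hat v=\frac12(\hat g^++\hat g^-)$, and hence
\[
\hat v^\pm=\hat g^\pm-\tfrac12\tau R_\pm V\cA^{-1}(\hat g^++\hat g^-).
\]
We write this as $\hat{\mathbf v}=\mathcal M(\tau)\hat{\mathbf g}$, where $\mathbf v=(v^+,v^-)$ and $\mathbf g=(g^+,g^-)$. By \eqref{resolvent} and the identity $\cA(\tau)^{-1}-\cA(\tau')^{-1}=\cA(\tau)^{-1}(\cA(\tau')-\cA(\tau))\cA(\tau')^{-1}$,
\[
\|\mathcal M(\tau)\|\lesssim\jb\tau^2,\qquad\|\mathcal M(\tau)-\mathcal M(\tau')\|\lesssim\jb\tau^4|\tau-\tau'|^{3/4}\quad\text{for }|\tau-\tau'|\le1 .
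\]

For $n\ge1$, let $K_n$ be convolution in time with $n\exp(-nt)1_{t>0}$. Its symbol is $(1+\tau/n)^{-1}$, and it is bounded on $\cL^0$ uniformly in $n$ and $T$. Lemma \ref{lem mult}, applied to $(1+\tau/n)^{-4}\mathcal M(\tau)$, gives $\|K_n^4\mathbf v\|_{\cL^0}\le C_n\|\mathbf g\|_{\cL^0}$. Only the values of $\mathbf g$ on $[0,T]$ enter this bound. Since $\mathbf v(0)=0$,
\[
\mathbf v-K_n^4\mathbf v=\frac1n\sum_{k=1}^4K_n^k\p_t\mathbf v .
\]
By Lemma \ref{lem pressure}, the right side is $O((X+\eps)/n)$ in $\cL^0$. Choose $n$ large in terms of $\delta$.
\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Theorem \ref{thm main}]
{\bf (i) implies (ii).} Under \eqref{boot}, Propositions \ref{prop high} and \ref{prop low}, with $\delta$ small, give
\[
X(T)\le C_1\big(\eps+X(T)^2\big),
\]
where $C_1$ does not depend on $T$. By Lemma \ref{lem local}, $X$ is continuous in $T$. We may enlarge $C_1$ so that $X(0)\le C_1\eps$. If $\eps_0$ is small, a continuity argument gives $X(T)\le2C_1\eps$ on the whole interval of existence. With Lemma \ref{lem rho} this proves \eqref{stab} on that interval. The $H^N$ norm of the solution stays bounded and $\inf\rho$ is constant, so the solution is global.

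{\bf Scattering.} By Lemma \ref{lem pressure}, $\Omega|\mathcal F^\pm|_{N-1}\in L^2(\R_+\times\R^d)$. Apply Lemma \ref{lem free} with the source $1_{(t_1,t_2)}\p^\alpha\mathcal F^\pm$ for $|\alpha|\le N-1$. It shows that $z^\pm(t,\cdot\mp te)$ is Cauchy as $t\to\infty$ in the norm used in \eqref{scat}. Also $\|\p_t\rho\|_{N-1,2}\lesssim\|u\|_{N-1,-2}$, and the integral of the right side over $(t,\infty)$ is $O(\eps\jb t^{1/2-\sigma})$. This proves \eqref{scat}.

{\bf (ii) implies (i).} Suppose that (ii) holds and that $\xi$ is a trapped mode, which we may take real. By \eqref{mode}, $\p_y\xi$ and $\p_y^2\xi$ belong to $L^2$. Since $(\varrho\xi,\xi)>0$, there is a divergence-free $U_0\in C_c^\infty$ with $(\varrho U_0,\xi)\ne0$. Consider the solution with data $(\varrho,\nu U_0,e)$ for small $\nu>0$, and put
\[
\mathcal J(t):=\omega(\rho u,\xi)+i(b,\p_y\xi).
\]
By \eqref{MHD}, \eqref{mode} and \eqref{stab}, uniformly in $t$,
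\[
\tfrac{\dd}{\dd t}(\rho u,\xi)=-(b,\p_y\xi)+O(\nu^2),\qquad\tfrac{\dd}{\dd t}(b,\p_y\xi)=\omega^2(\rho u,\xi)+O(\nu^2).
\]
Thus $\mathcal J'=i\omega\mathcal J+O(\nu^2)$. Using \eqref{stab} once more,
\[
\nu\omega|(\varrho U_0,\xi)|-C\nu^2t\le|\mathcal J(t)|\le C\nu\sum_\pm\big\|\jb{t\pm y}^{-\sigma}(\xi,\p_y\xi)\big\|_0 .
\]
Divide by $\nu$, let $\nu\to0$, and then let $t\to\infty$. The right side tends to zero by dominated convergence, a contradiction.
\end{proof}

\section{Non-trapping densities}\label{sect generic}

\begin{proof}[Proof of Theorem \ref{thm generic}]
{\bf Step 1: Openness.} Let $\varrho_n\to\varrho$ in $\cD$, and suppose that $\varrho_n$ has a trapped mode with frequency $\omega_n$. By Lemmas \ref{lem Fredholm} and \ref{lem kernel}, the sequence $\omega_n$ is bounded. At any limit point $\omega$, the operator $\cA_\varrho(i\omega)$ is a norm limit of non-invertible operators, so it is not invertible. Since $\cA_\varrho(0)=\Id$, we have $\omega>0$. The same two lemmas show that $\varrho$ has a trapped mode with frequency $\omega$.

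{\bf Step 2: Analytic continuation.} Let $V$ be supported in a ball $K$. With respect to the splitting of $\cH$ into fields supported inside and outside $K$, the operator $\cA_{1+\lambda V}(\tau)$ is triangular. Its diagonal entries are $\Id$ and
\[
\cA_K(\lambda,\tau):=\Id+\lambda\tau1_KR(\tau)V\quad\text{on }L^2(K).
\]
So for $\lambda\in I$ and $\re\tau\ge0$, the operator $\cA_K(\lambda,\tau)$ is Fredholm of index zero, and it is invertible exactly when $\cA_{1+\lambda V}(\tau)$ is.

If $t_0$ is large and $t\ge t_0$, the kernel of $1_K\mathcal T_\pm(t)1_K$ is $-t^{-d}\nab^2\Gamma(\pm e+(x-\tilde x)/t)$. This expression is bounded and holomorphic for complex $|t|\ge t_0$. When $\re\tau>0$ and $\im\tau>0$, we may therefore replace the path $[t_0,\infty)$ in the definition of $1_KR_\pm(\tau)1_K$ by $t_0-i[0,\infty)$. The resulting formula extends $\cA_K$ holomorphically to $\{\lambda\in\mathbb C,\ \im\tau>0\}$.

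{\bf Step 3: Proof of (b).} We use a Puiseux series argument in the manner of Howland \cite{Howland}. Let $E$ be the set of $\lambda\in I$ for which $1+\lambda V$ has a trapped mode, and let $\lambda_0\in I$ be an accumulation point of $E$. By Step 1 there are real points $(\lambda_k,\omega_k)\to(\lambda_0,\omega_0)$, with $\lambda_k\ne\lambda_0$ and $\omega_0>0$, at which $\cA_K(\lambda,i\omega)$ is not invertible. We may assume that all $\lambda_k-\lambda_0$ have the same sign $\iota$.

By a Lyapunov--Schmidt reduction, there is a holomorphic function $D(\lambda,\omega)$ near $(\lambda_0,\omega_0)$ that vanishes exactly where $\cA_K(\lambda,i\omega)$ is not invertible. By Lemma \ref{lem Fredholm},
\begin{equation}\label{nozero}
D(\lambda,\omega)\ne0\quad\text{if }\lambda\text{ is real and }\im\omega<0 .
\end{equation}
In particular $D(\lambda_0,\cdot)\not\equiv0$. By the Weierstrass preparation theorem and Puiseux's theorem, the zero set of $D$ near $(\lambda_0,\omega_0)$ is a finite union of curves
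\[
\lambda=\lambda_0+\iota s^q,\qquad\omega=\omega_0+\sum_{n\ge1}c_ns^n,\qquad s\in\mathbb C\text{ small},
\]
with integers $q\ge1$. One curve contains infinitely many of the points $(\lambda_k,\omega_k)$. After multiplying $s$ by a $q$-th root of unity, infinitely many of them have parameters $s_k>0$. Since $\im\omega$ vanishes at these $s_k$ and $s_k\to0$, all the $c_n$ are real.

Suppose that $c_n\ne0$ for some $n$ not divisible by $q$, and take the least such $n$. At $s=\delta\exp(\pm i\pi/q)$ the value of $\lambda$ is real, and
\[
\im\omega=\pm c_n\delta^n\sin(n\pi/q)+o(\delta^n)\qquad(\delta\downarrow0).
\]
For one of the two signs this contradicts \eqref{nozero}. Hence $\omega$ is a power series in $\lambda-\lambda_0$ with real coefficients, and $E$ contains a neighbourhood of $\lambda_0$.

The set of accumulation points of $E$ in $I$ is therefore both open and closed. It does not contain $0$, because $E$ is closed by Step 1 and $\cA_1\equiv\Id$. Since $I$ is connected, this set is empty.

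{\bf Step 4: Proof of (a).} Every $\varrho\in\cD$ is a limit of densities $1+V$ with $V\in C_c^\infty$. By (b), each of these is a limit of non-trapping densities $1+\lambda V$ with $\lambda\to1$. Openness was proved in Step 1.

{\bf Step 5: Proof of (c).} We use Weidmann's dilation argument \cite{Weidmann}. Let $\xi$ be a real trapped mode. The field $\xi_\lambda(x):=\xi(\lambda x)$ is divergence free and solves $\p_y^2\xi_\lambda+\omega^2\PP(\lambda^2\varrho(\lambda\,\cdot)\xi_\lambda)=0$. Pair this equation with $\xi$, pair \eqref{mode} with $\xi_\lambda$, and subtract:
\[
\int\big(\lambda^2\varrho(\lambda x)-\varrho(x)\big)\,\xi_\lambda\cdot\xi\dd x=0 .
\]
Divide by $\lambda-1$ and let $\lambda\to1$. Since $x\cdot\nab\varrho$ is bounded and continuous, and $\xi_\lambda\to\xi$ in $L^2$, we get $\int(2\varrho+x\cdot\nab\varrho)|\xi|^2\dd x=0$. This is impossible under the hypothesis of (c).
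\end{proof}

\appendix
\section{Preliminary lemmas}\label{sect app}

We use the standard product estimate
\begin{equation}\label{product}
\|\p^\beta f\,\p^{\beta'}g\|_{0,\gamma+\gamma'}\lesssim\|f\|_{k,\gamma}\|g\|_{k,\gamma'},\qquad k\ge2,\quad|\beta|+|\beta'|\le k .
\end{equation}
It also holds on the slabs $\Sigma_c$, uniformly in $c$.

\begin{lem}[Weighted singular integrals]\label{lem CZ}
\leavevmode
\begin{itemize}
\item[(a)] $\PP$ and $\QQ$ are bounded on $H^k_\gamma$ for $0\le\gamma<1$.
\item[(b)] Let $S=\p^\beta\Delta^{-1}$ with $|\beta|=3$, and let $w(y)$ be either $\jb{t+y}^\sigma\jb{t-y}^\sigma$ or $\min\{\jb y^\sigma,n\}$. Then $\|wSf\|_0\lesssim\|w|f|_1\|_0$, uniformly in $t$ and $n\ge1$.
\end{itemize}
\end{lem}
\begin{proof}
Part (a) follows from Stein's theorem \cite{Stein} that the Riesz transforms are bounded on $L^2(|x|^{2\gamma}\dd x)$ for $|\gamma|<d/2$.

For (b), use a partition of unity in $y$ to write $f=\sum_{m\in\mathbb Z}f_m$, with $f_m$ supported in $\{|y-m|\le1\}$. Let $c_m:=\|f_m\|_1$. Then
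\[
\|Sf_m\|_{L^2(|y-k|\le1)}\lesssim\jb{k-m}^{-2}c_m .
\]
For $|k-m|\le3$ this is Plancherel's theorem. Otherwise it is Young's inequality in $x'$, since the kernel of $S$ is $O(|x|^{-d-1})$. The first weight satisfies
\[
w(k)\lesssim\jb{k-m}^\sigma w(m)+\jb{k-m}^{2\sigma}.
\]
The sequence $\jb k^{\sigma-2}$ is summable, and $\jb k^{2\sigma-2}$ is square summable. So Young's inequality on $\mathbb Z$ bounds $\|wSf\|_0$ by a multiple of $(\sum w(m)^2c_m^2)^{1/2}+\sum c_m$. The second sum is controlled by the first, because $\sum w(m)^{-2}\lesssim1$. For the second weight the term $\jb{k-m}^{2\sigma}$ is absent.
\end{proof}

\begin{lem}[Elliptic estimate]\label{lem elliptic}
Let $\rho-1\in H^N$, $\inf\rho>0$ and $k\in\{0,N-1\}$. If $\Pi=\QQ\Pi\in H^k$ and $\QQ(\rho^{-1}\Pi)=\QQ G$, then $\|\Pi\|_k\le C\|G\|_k$. The constant depends only on $\inf\rho$ and $\|\rho-1\|_N$.
\end{lem}
\begin{proof}
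For $k=0$, pair the equation with $\Pi$. For $k=N-1$, apply $\p^\alpha$ with $|\alpha|\le N-1$ and pair with $\p^\alpha\Pi$. This gives $\|\Pi\|_{N-1}\lesssim\|G\|_{N-1}+\|\Pi\|_{N-2}$, and interpolation finishes the proof.
\end{proof}

\begin{lem}[Causal multipliers]\label{lem mult}
Let $\mathfrak m(\tau)$ be a bounded family of operators on a Hilbert space, norm continuous for $\re\tau\ge0$ and holomorphic for $\re\tau>0$. Suppose that $\|\mathfrak m(i\omega)-\mathfrak m(i\omega')\|\lesssim|\omega-\omega'|^{3/4}$. For $g\in L^2(\R_+)$, let $f$ have Laplace transform $\mathfrak m\hat g$. Then $\|\jb t^\sigma f\|_{L^2(0,T)}\le C\|\jb t^\sigma g\|_{L^2(0,T)}$, with $C$ independent of $T$.
\end{lem}
\begin{proof}
By the Paley--Wiener theorem, $f|_{(0,T)}$ depends only on $g|_{(0,T)}$. So we may assume that $g=0$ for $t>T$. The quantity $\|\jb t^\sigma g\|_{L^2}^2$ is equivalent to
\[
\int\|\hat g(i\omega)\|^2\dd\omega+\iint_{|\omega-\omega'|\le1}\frac{\|\hat g(i\omega)-\hat g(i\omega')\|^2}{|\omega-\omega'|^{1+2\sigma}}\dd\omega\dd\omega' .
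\]
Multiplication by $\mathfrak m$ is bounded for this norm because $\sigma<\frac34$.
\end{proof}

\begin{lem}[Local theory]\label{lem local}
Let $(\rho_0-1,u_0,b_0)\in H^N$, $\inf\rho_0>0$ and $\nab\cdot u_0=\nab\cdot b_0=0$. Then \eqref{MHD} has a unique solution with $(\rho-1,u,b,\nab p)\in C([0,T];H^N)$, where $T>0$ depends only on $\inf\rho_0$ and the $H^N$ norm of the data. If the quantity $\eps$ in \eqref{data} is finite, then on every compact interval of existence $\rho-1$ is bounded in $H^N_4$, and $\jb y^\sigma\p^\alpha z$ is continuous in $L^2$ for $|\alpha|\le N$.
\end{lem}
\begin{proof}
The first assertion is the classical local theory; see \cite{Secchi,ZF}. The background field does not affect the energy method behind it. The system is symmetric hyperbolic apart from the pressure, and
\[
\nab\cdot(\rho^{-1}\nab p)=\nab\rho^{-1}\cdot\p_Bb+\rho^{-1}\p_ib_j\p_jb_i-\p_iu_j\p_ju_i\in H^{N-1},
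\]
so $\nab p$ loses no derivative.

For the second assertion, the weighted bound for $\rho-1$ is the usual transport estimate. Let $w_n:=\min\{\jb y^\sigma,n\}$ and
\[
E_n:=\sum_{|\alpha|\le N}\int w_n^2\big(\rho|\p^\alpha u|^2+|\p^\alpha b|^2\big)\dd x .
\]
By \eqref{p2} and Lemma \ref{lem CZ}, $\|w_n|\nab p|_{N-1}\|_0\le C(1+E_n^{1/2})$, where $C$ depends on the solution but not on $n$. In the energy identity for $E_n$, integrate the pressure term by parts when $\alpha\ne0$, and use $|w_n'|\le w_n$. This gives $|E_n'|\le C(1+E_n)$. So $\lim_nE_n$ is finite and Lipschitz in $t$. Together with continuity in $H^N$, this gives continuity in the weighted space.
\end{proof}

\end{document}
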